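\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ex}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\mm}{\mathbf m}
\newcommand{\kk}{\mathsf k}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\He}{He}
\DeclareMathOperator{\gain}{gain}

\title[Riesz products over trees and simple Lebesgue spectrum]
{On Riesz products over trees and group actions with simple Lebesgue spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A probability preserving action of a countable group has {\it simple Lebesgue spectrum\/} if the translates of one function form an orthonormal basis of the space of functions with zero mean. The existence of such actions is the group version of a problem of Banach. We prove that every countable group containing a non-abelian free subgroup, for example $\mathrm{SL}_3(\Z)$ or any non-amenable linear group, has a free mixing action with simple Lebesgue spectrum. More generally, every orthogonal representation commensurable with the regular one is a Koopman representation. If the nontrivial conjugacy classes of the group are infinite, this realizes all absolutely continuous spectra, and the multiplicity can be any positive real number. The invariant measures are built from Riesz products indexed by the group.
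\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the smallest possible size of an absolutely continuous spectrum of a group action. Bernoulli shifts have Lebesgue spectrum of infinite multiplicity, because products of coordinates are orthogonal to the coordinates themselves. To get multiplicity one we need a stationary process for which every square integrable function is, up to a constant, a limit of {\it linear\/} functions. We construct such processes on all groups containing the free group $F_2$. These groups have no Rokhlin lemma, and we assume nothing about their geometry or their normal subgroups. In the theory of rank one systems a Riesz product describes the spectral measure. Here it will define the invariant measure itself.

\subsection{Spectral invariants of group actions}

Let a countable group $\Gamma$ with identity $e$ act on a Lebesgue probability space, preserving the measure $\nu$. The {\it Koopman representation\/} is the induced representation on the space $L^2_0(\nu)$ of functions with zero mean. Hilbert spaces are real unless stated otherwise, and $\lambda$ is the left regular representation on $\ell^2(\Gamma)$.

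The spectrum is {\it absolutely continuous\/} if the Koopman representation is contained in $\lambda^{\oplus\infty}$. It is {\it Lebesgue of multiplicity $n$} if this representation is isomorphic to $\lambda^{\oplus n}$, and {\it simple Lebesgue\/} if $n=1$. Recall that $\Gamma$ is {\it ICC\/} if all its nontrivial conjugacy classes are infinite. For an infinite ICC group the complex subrepresentations of $\lambda_{\mathbb C}^{\oplus\infty}$ are classified by their von Neumann dimension $d\in[0,\infty]$, which plays the role of the multiplicity.

\begin{defn}
An orthogonal representation $\pi$ is {\it commensurable with $\lambda$} if $\pi\subset\lambda^{\oplus k}$ and $\lambda\subset\pi^{\oplus k}$ for some finite $k$.
\end{defn}

\subsection{The problems of Banach and Rokhlin}

The question of simple Lebesgue spectrum goes back to Banach (see \cite{Ulam}), and Rokhlin \cite{Rokhlin} asked for automorphisms with Lebesgue spectrum of finite multiplicity. For special groups there are algebraic examples. The multiplicative group of a countable field acts on the dual of the additive group and permutes the nontrivial characters simply transitively (cf.\ Kirillov \cite{Kirillov}). Mathew and Nadkarni \cite{MN} found a transformation with a Lebesgue component of multiplicity two, and Guenais \cite{Guenais} linked simple Lebesgue components with flat polynomials.

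Prikhod'ko presented rank one constructions for $\R$ in \cite{P1} and for $\R^d$ in \cite{P2}, based on Riesz products of flat trigonometric sums. His flatness estimates are disputed in \cite{elA}, and we do not use them. The case $\Gamma=\Z$ was settled in the recent preprint \cite{OAI} by a smooth diffeomorphism of the three-torus. All these analytic constructions rest on commutative Fourier analysis. For general groups it is known that Bernoulli shifts, and actions of completely positive outer entropy, have Lebesgue spectrum of infinite multiplicity (see \cite{Seward}). We know of no earlier action of $\mathrm{SL}_3(\Z)$ with Lebesgue spectrum of finite multiplicity.

\subsection{Processes and covariance operators}

From now on $\Gamma$ is a countable group containing $F_2$. Let $\cN$ be the algebra of bounded operators on $\ell^2(\Gamma)$ commuting with $\lambda$. Their matrices satisfy $T(sx,sy)=T(x,y)$, and $\tau(T)=T(e,e)$ is a faithful normal trace. For a square matrix over $\cN$ we let $\tau$ be the sum of the traces of the diagonal entries. We write $\|T\|$ for the operator norm, and
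$$
\|T\|_2^2=\tau(T^*T),\qquad |T|_1=\sum_y|T(e,y)|\ge\|T\|.
$$
The operators with $|T|_1<\infty$ form a Banach $*$-algebra $\cN_1$. A function of $x_1,\dots,x_n\in\Gamma$, in particular a matrix, has {\it finite range\/} if it vanishes unless all $x_i^{-1}x_j$ lie in a fixed finite set.

A {\it process\/} is a random field $\xi=(\xi_x)_{x\in\Gamma}$ with values in a finite alphabet $\cA$, whose law $\nu$ is invariant under left translations. A function $f$ on $\cA^\Gamma$ is {\it local\/} if it depends on finitely many coordinates. We put $f_x=f((\xi_{xy})_{y\in\Gamma})$ and $(Tf)_x=\sum_yT(x,y)f_y$. The matrix $\Cov_\nu(f,g)$ has entries $\Cov(f_x,g_y)$, and $\Cov_\nu f=\Cov_\nu(f,f)$ is the analogue of the spectral density of $f$. The same notation is used for columns of functions.

\begin{defn}
The {\it cumulants\/} of a process are the signed measures $\kappa_B$ on $\cA^B$, for finite nonempty $B\subset\Gamma$, determined by
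\begin{equation}\label{eCum}
\operatorname{law}(\xi_x:x\in B)=\sum_{\text{partitions $\Pi$ of }B}\ \bigotimes_{B'\in\Pi}\kappa_{B'}.
\end{equation}
The process and its law are called {\it tame\/} if for some $C$ and all $n$
$$
\sum_{B\ni e,\ |B|=n}\|\kappa_B\|\le C^n,
$$
where $\|\kappa_B\|$ is the total variation.
\end{defn}

The integral of $\prod_{x\in B}\varphi_x(\xi_x)$ against $\kappa_B$ is the joint cumulant of the variables $\varphi_x(\xi_x)$. We denote it by $\kappa_B(\varphi_x)$. Independent identically distributed (i.i.d.)\ processes are tame.

\subsection{Perturbation by flat kernels}

Let $A$ be the sum of $M$ suitably chosen free translations, divided by $\sqrt M$. This is an analogue of a trigonometric sum with coefficients $0$ and $1$. The kernel $K_M=AA^*-1$ has entries at most $1/M$, while $\|K_M\|_2\to1$. Our principal tool says that such a kernel can be added to the covariance of any tame process, with a coefficient that does not depend on the process.

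\begin{thm}\label{tPert}
There are self-adjoint operators $K_M\in\cN$ satisfying
\begin{equation}\label{eK}
\|K_M\|\le3,\quad \|K_M\|_2\le1,\quad \tau(RK_M)\to0,\quad \tau(RK_M^2)\to\tau(R)
\end{equation}
for all $R\in\cN$ as $M\to\infty$, and having the following property. Let $\nu$ be tame, let $f$ be a finite column of local functions, and let $V^0$ be a local function with $\|\Cov_\nu V^0\|\le1$. Put $u=\Cov_\nu(f,V^0)$. Then there are tame measures $\nu_M$ on the same space such that $\Ex_{\nu_M}f\to\Ex_\nu f$ and
$$
\Bigl\|\Cov_{\nu_M}f-\Cov_\nu f-\tfrac1{16}\,uK_Mu^*\Bigr\|\to0 .
$$
\end{thm}

\subsection{Main result}

\begin{thm}\label{tMain}
Let $\Gamma$ be a countable group containing $F_2$. Every orthogonal representation commensurable with $\lambda$ is isomorphic to the Koopman representation of an essentially free mixing probability preserving action of $\Gamma$.
\end{thm}

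\begin{cor}\label{cSimple}
Every countable group containing $F_2$ has an essentially free mixing action with simple Lebesgue spectrum, and one with Lebesgue spectrum of any given finite multiplicity.
\end{cor}

By the Tits alternative \cite{Tits} this covers all non-amenable countable linear groups. It also covers $F_2\times\Lambda$ for an arbitrary countable group $\Lambda$. The method gives nothing for groups without free subgroups.

\begin{cor}\label{cICC}
If $\Gamma$ is ICC and contains $F_2$, then every nonzero subrepresentation of $\lambda_{\mathbb C}^{\oplus\infty}$ is a complex Koopman representation. Thus every multiplicity $d\in(0,\infty]$ occurs.
\end{cor}

{\it Sketch of the proof.} Take $\pi=\lambda$, and let $X$ be the coordinate process on $\{\pm1\}^\Gamma$. Given a local function $g$, let $r$ be the error of its best linear prediction from $X$. We apply Theorem~\ref{tPert} to a function which combines normalized versions of $r$ and of $tX$, where $t$ is small. The squared prediction error is multiplied by at most $1-ct^2$, and $\Cov X$ is multiplied by a factor close to $1+t^2K_M/16$. We repeat this with $\sum t_n^2=\infty$ and $\sum t_n^4<\infty$. The first condition makes every function linear in the limit. The second is the familiar condition of square summability for a Riesz product, and it keeps the spectral density of $X$ square integrable and nondegenerate.

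The principle of using many weak steps, whose gain in prediction outweighs their damage to the spectral density, also underlies \cite{OAI}. The mechanism of a single step is different here. It uses the cluster expansion of Koteck\'y and Preiss \cite{KP}, together with the device of orienting a tree towards a root, which is classical in harmonic analysis on free groups (see \cite[Ch.~2]{Pisier}).

\section{Cluster expansion method}

\subsection{Preliminary lemmas}

Consider a countable set of {\it pieces\/} $\gamma$, each with a finite nonempty {\it support\/} $s(\gamma)$ and a weight $w(\gamma)\ge0$. Suppose that to each finite set $\cS$ of pieces a real number $W(\cS)$ is assigned, so that $W(\emptyset)=1$,
$$
|W(\cS)|\le\prod_{\gamma\in\cS}w(\gamma),
$$
and $W(\cS\cup\cS')=W(\cS)W(\cS')$ whenever no support from $\cS$ meets a support from $\cS'$. Define coefficients $c(\mm)$, indexed by finitely supported multi-indices $\mm=(\mm_\gamma)$, by the formal identity
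$$
\log\sum_{\cS}W(\cS)\prod_{\gamma\in\cS}z_\gamma=\sum_{\mm}c(\mm)z^{\mm}.
$$
The coefficient of the monomial $z_\gamma$ is $W(\{\gamma\})$.

\begin{lem}\label{lCluster}
Let $a>0$ and $z_\gamma\ge0$ satisfy
\begin{equation}\label{eKP}
\sum_{\gamma:\ v\in s(\gamma)}z_\gamma w(\gamma)\exp(2a|s(\gamma)|)\le a\qquad\text{for every point }v.
\end{equation}
Then for every $\gamma$
$$
\sum_{\mm:\ \mm_\gamma\ge1}|c(\mm)|z^{\mm}\le z_\gamma w(\gamma)\exp(2a|s(\gamma)|).
$$
If there are finitely many pieces, then $\sum_\cS W(\cS)\prod z_\gamma=\exp\sum c(\mm)z^\mm>0$.
\end{lem}

\begin{proof}
We use the following theorem (\cite{KP}, \cite[Theorem~1]{Ueltschi}). Let finitely many objects $Q$ carry activities $\zeta(Q)$, numbers $a(Q)\ge0$ and a symmetric reflexive relation of incompatibility. Assume that for every $Q$ the sum of $|\zeta(Q')|\exp a(Q')$ over all $Q'$ incompatible with $Q$ is at most $a(Q)$. Let $Z$ be the sum of $\prod\zeta(Q)$ over pairwise compatible collections. Then the power series of $\log Z$ in the activities converges absolutely, and its terms involving $Q$ have total absolute value at most $|\zeta(Q)|\exp a(Q)$.

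We may assume that there are finitely many pieces. Join two pieces if their supports meet, and let $Q$ range over connected sets of pieces. Let $\sigma_i(\gamma)$ be the sum of $\prod_{\gamma'\in Q}z_{\gamma'}w(\gamma')\exp(a|s(\gamma')|)$ over those $Q$ which have a spanning tree of depth at most $i$ rooted at $\gamma$. Removing the root, we get by induction and \eqref{eKP}
$$
\sigma_{i+1}(\gamma)\le z_\gamma w(\gamma)\exp(a|s(\gamma)|)\prod_{\gamma'\text{ meets }\gamma}(1+\sigma_i(\gamma'))\le z_\gamma w(\gamma)\exp(2a|s(\gamma)|).
$$
Let $s(Q)$ be the union of the supports, and call $Q,Q'$ incompatible if these unions meet. The last bound and \eqref{eKP} show that the theorem applies with $\zeta(Q)=W(Q)\prod_{\gamma\in Q}z_\gamma$ and $a(Q)=a|s(Q)|$. It remains to sum its conclusion over $Q\ni\gamma$.
\end{proof}

\begin{rem}\label{rMarks}
A {\it mark\/} is a pair $(x,\varphi)$, where $x\in\Gamma$ and $\varphi$ is a function on the alphabet. Suppose that pieces carry sets of marks. Suppose also that every moment $\Ex\prod_{x\in B}\varphi_x(\xi_x)$ equals, up to a common constant factor, the sum of $W(\cS)$ over the sets $\cS$ carrying exactly the marks $(x,\varphi_x)$, each once. The cumulant $\kappa_B(\varphi_x)$ is the coefficient of $\prod t_x$ in $\log\Ex\prod(1+t_x\varphi_x(\xi_x))$. Hence it is the sum of $c(\mm)$ over the multi-indices carrying exactly these marks, each once. We use this when finitely many pieces are involved and \eqref{eKP} holds with positive $z_\gamma$ which are at least $1$ on unmarked pieces, so that the series converge.
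\end{rem}

\begin{lem}\label{lLocal}
Let $\xi^1,\dots,\xi^r$ be independent tame processes, and let $f$ be a local function of them with values in a finite set. Then the process $(f_x)$ is tame.
\end{lem}

\begin{proof}
Let $f_x$ depend on the window $xF\times\{1,\dots,r\}$, where $F\ni e$ is finite. A piece consists of a finite nonempty set $B\subset\Gamma$, a value of $f$ prescribed at each $x\in B$, and a partition of $BF\times\{1,\dots,r\}$ into blocks, each contained in one layer. We require that the blocks and the windows of the points of $B$ form a connected hypergraph. The support is $BF$, and $w$ is the product of the norms of the cumulants of the blocks. If the supports in $\cS$ are disjoint, let $W(\cS)$ be the integral of the indicator of the prescribed values against the product of the cumulants. Otherwise put $W(\cS)=0$. By \eqref{eCum} we are in the situation of Remark~\ref{rMarks}, the marks being indicators of values.

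A piece with $|B|=n$ has $N\le r|F|n$ points. Starting at any of them, choose a spanning tree which enters each block once and attaches the other points of the block to the entrance point, all remaining edges lying within windows. There are at most $8^N$ plane trees on $N$ vertices with two kinds of edges. Given such a tree, a window edge can be laid in at most $r|F|^2$ ways, and the blocks of size $i$ through a known point have total weight at most $C^i$. The set $B$ and the values can then be chosen in $C^N$ ways. So the pieces with $|B|=n$ whose support contains a given point have total weight at most $C^n$, with a new $C$.

Thus \eqref{eKP} holds with $a=1$ and $z_\gamma=\theta^{|B|}$ for small $\theta>0$. Lemma~\ref{lCluster} gives $\sum_{B\ni e}\theta^{|B|}\|\kappa_B\|\le1$ for the cumulants of $(f_x)$.
\end{proof}

In particular $\Cov_\nu(f,g)\in\cN_1$ for local $f,g$ and tame $\nu$.

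\subsection{White processes}

For a real-valued process $V$ let $\kk_n(x_1,\dots,x_n)$ be the joint cumulant of $V_{x_1},\dots,V_{x_n}$, repetitions being allowed. These tensors are additive under independent sums. The formula of Leonov and Shiryaev \cite{LS} states that for $d_x\ge1$
\begin{equation}\label{eLS}
\kappa_B(V_x^{d_x})=\sum_{\Pi}\prod_{I\in\Pi}\kk_{|I|}(I).
\end{equation}
Here $\Pi$ runs over the partitions of the list in which each $x\in B$ occurs $d_x$ times, subject to the condition that the parts form a connected hypergraph on $B$.

Put $|\kk_n|_1=\sum|\kk_n(e,x_2,\dots,x_n)|$. A connected product of invariant tensors, summed with one point fixed, is bounded by the product of their norms. The partition with one part contributes $\kk_n$ itself, $n=\sum d_x$. By induction on $n$, therefore, the left sides of \eqref{eLS} determine the tensors $\kk_n$, and $|\kk_n|_1<\infty$ for a tame process.

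\begin{defn}
A real-valued tame process is {\it white\/} if $\kk_1=0$, $\kk_2$ is the identity matrix, $\kk_3=0$, and $\kk_4,\kk_5$ have finite range.
\end{defn}

\begin{lem}\label{lWhite}
Let $\xi$ be tame, let $V^0$ be a local function with $\|\Cov V^0\|\le1$, and let $\eps>0$. There are a finite range operator $Q\in\cN$ with $\|Q-1\|<\eps$ and a tame process $N$, independent of $\xi$, such that $V=\frac12(QV^0+N)$ is white.
\end{lem}

\begin{proof}
We may assume $\Ex V^0=0$. Let $\delta>0$ be a small absolute constant. We add several noises, each independent of all that precedes it. Tameness is preserved by Lemma~\ref{lLocal}.

{\it Second order.} Put $T=\Cov V^0$ and $L=|T|_1+1$. Choose a real polynomial $q$ with $|q-1|<\eps/2$ on $[0,1]$ and $tq(t)^2<2$ on $[-L,L]$. Let $\mathcal C$ be the closure in $\cN_1$ of the finite sums $\sum B_iB_i^*$ with $B_i$ of finite range. This cone is invariant under the maps $S\mapsto PSP^*$, $P\in\cN_1$. Writing $T=\sum_s t_sU_s$, where $t_s=|T(e,s)|$ and $U_s$ is a right translation with a sign, we have
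$$
L\pm T=1+\tfrac12\sum_st_s(1\pm U_s)(1\pm U_s)^*\in\mathcal C.
$$
By the Markov--Luk\'acs theorem, a polynomial which is nonnegative on $[-L,L]$ is a sum of terms $(L\pm t)P(t)^2$. Hence $2-q(T)Tq(T)\in\mathcal C$. Approximating $q(T)$ in $\cN_1$, we find finite range $Q$ and $B_i$ with $\|Q-1\|<\eps$ and $|QTQ^*+\sum B_iB_i^*-2|_1<\delta$. Put $V^1=QV^0+\sum B_i\eta^i$, where the $\eta^i$ are independent fields of i.i.d.\ symmetric signs. Then $|\Cov V^1-2|_1<\delta$.

{\it Third order.} Restrict the tensor $\kk_3$ of $V^1$ to a finite range containing the diagonal, so that the remainder has norm less than $\delta$. The restriction is the sum of the translates of a finitely supported symmetric tensor: multiply it by $\frac13\#\{i:x_i=e\}$. By polarization the latter tensor is a finite sum $\sum_jb_j^{\otimes3}$ with finitely supported real $b_j$. Add the noise $\sum_{j,s}b_j(s^{-1}x)\theta^j_s$, where the $\theta^j_s$ are i.i.d.\ two-valued variables with mean $0$, third moment $-1$ and very small variance. This cancels the restriction, and we can make it change the covariance by less than $\delta$ in $\cN_1$. Then add a multiple of i.i.d.\ symmetric signs to make the variance exactly $3$. Call the result $V^2$.

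For the process $V^2$, let $r_2$ be the off-diagonal part of $\kk_2$ and let $r_3=\kk_3$. Let $r_4,r_5$ be the parts of $\kk_4,\kk_5$ outside a large finite range. These tensors are symmetric and invariant, vanish at $(x,\dots,x)$, and have norms less than $2\delta$. Put $r_1=0$.

{\it Exact cancellation.} Let $\mu$ be the uniform law on a symmetric set of six real points, with variance $1$. Let $\kk_n^0$ be the cumulant tensors of the i.i.d.\ process with marginal $\mu$. Choose $\psi_1,\dots,\psi_5$ with $\int\psi_d(t)t^i\,d\mu=\delta_{di}$ for $0\le i\le5$. For $|B|\ge2$ and $d_x\ge1$ with $\sum d_x\le5$, let $\kappa^*_B(d)$ be the right side of \eqref{eLS} computed from the tensors $\kk_n^0-r_n$. Put
$$
\rho_B(\zeta)=\sum_d\kappa_B^*(d)\prod_{x\in B}\psi_{d_x}(\zeta_x).
$$
Since $\kk_n^0$ is supported on the diagonal, each nonzero term of $\kappa^*_B(d)$ contains a factor $r_n$. Hence $\sum_{B\ni e}\sup|\rho_B|=O(\delta)$, with an absolute constant.

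For finite $\Lambda\subset\Gamma$, sum $\prod\rho_B$ over all collections of disjoint subsets $B\subset\Lambda$ with $2\le|B|\le5$. For small $\delta$ the sum is positive, by Lemma~\ref{lCluster} with $a=1$ and $z_\gamma=1$. As $\int\psi_d\,d\mu=0$, these sums are consistent probability densities with respect to $\mu^\Lambda$. They define a process $\zeta$ with marginal $\mu$ and cumulants $\rho_B\mu^B$ for $|B|\ge2$. It is tame, and by \eqref{eLS} its tensors of order $n\le5$ are $\kk_n^0-r_n$. Therefore $\frac12(V^2+\zeta)$ is white.
\end{proof}

\subsection{Positive symmetric polynomials}

Define Hermite polynomials by $\exp(tu-\sigma t^2/2)=\sum\He_d(u;\sigma)t^d/d!$, and let $e_d$ be the elementary symmetric polynomials.

\begin{lem}\label{lPos}
For every $v\in\R$ there is a finitely supported sequence $a_d(v)$, $d\ge0$, with $a_d(v)=2^{-d}\He_d(v;1)$ for $d\le5$, such that
$$
\sum_da_d(v)\,m^{-d/2}e_d(b_1,\dots,b_n)>0
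$$
for all sufficiently large real $m$, all $0\le n\le2m$ and all $b_i=\pm1$.
\end{lem}

\begin{proof}
Let $\mu$ be the normal law $N(0,2)$. Consider the probability measures $P\mu$, where $P$ is a polynomial positive on $\R$. The vectors of their first five moments form a convex set. Its closure contains the moment vector of every absolutely continuous probability measure with finite sixth moment, because the square root of the density with respect to $\mu$ can be approximated by polynomials in $L^2((1+u^6)\mu)$. Perturbing the density of $N(v,1)$ on an interval, we see that its moment vector is an interior point of this closure, hence belongs to the convex set. Choose a corresponding $P$ and write $P=\sum a_d\He_d(\cdot\,;2)/d!$. With a standard normal variable $Z$, orthogonality gives, for $d\le5$,
$$
a_d=2^{-d}\,\Ex\He_d(v+Z;2)=2^{-d}\He_d(v;1).
$$

The degree $D$ of $P$ is even, and $P(u)\ge\delta(1+u^D)$ for some $\delta>0$. So for $0\le\sigma\le2$
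\begin{equation}\label{eHeat}
\sum_da_d\He_d(u;\sigma)/d!=\Ex P(u+\sqrt{2-\sigma}\,Z)\ge\delta(1+u^D).
\end{equation}
Put $u=m^{-1/2}\sum b_i$, $\sigma=n/m$ and $E_d=d!\,m^{-d/2}e_d(b)$. Since $b_i^2=1$,
$$
E_{d+1}=uE_d-d\Bigl(\sigma-\frac{d-1}m\Bigr)E_{d-1}.
$$
The polynomials $\He_d(u;\sigma)$ satisfy the same recurrence without the term $(d-1)/m$. Hence the sum in the lemma differs from the left side of \eqref{eHeat} by $O(1/m)(1+u^D)$.
\end{proof}

\section{Riesz products over a tree}

\subsection{Outline of the method}

We attach to each $x\in\Gamma$ a positive factor $\Phi_x$, which couples a white process $V_x$ with auxiliary random signs at $M$ distant points. Two factors sharing a sign create a correlation of order $1/M$, and these correlations add up to $K_M$. The other terms of the product are indexed by diagrams. Because $V$ is white, every internal vertex of a diagram has at least four edges, so its weight is at most of order $M^{-2}$. It can be placed in about $M^2$ ways, and so the crude count is exactly at the border of convergence.

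Two observations improve the count. In a tree each point has only one neighbour nearer to the root, so cycles in a diagram reduce the number of choices. Diagrams consisting of doubled links escape this argument, and they do occur, for instance when $\Gamma$ has a centre. We exclude them by placing the signs on a random separated set.

\subsection{Choice of the translations}

\begin{lem}\label{lFree}
There is a sequence $h_1,h_2,\ldots$ freely generating a free subgroup of $\Gamma$, such that the sets $H_M=\{h_{M+1},\dots,h_{2M}\}$ have the following property. For every finite $F\subset\Gamma$ there is a finite $F'\subset\Gamma$ such that for all large $M$:
\begin{itemize}
\item[(i)] $hh'^{-1}\notin F$ for distinct $h,h'\in H_M$;
\item[(ii)] if $h^{-1}sl=h'^{-1}s'l'$, where $s,s'\in F$ and $h,h',l,l'\in H_M$ satisfy $h\ne h'$, $l\ne l'$, then this element belongs to $F'$.
\end{itemize}
\end{lem}

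\begin{proof}
Infinite free sequences exist in $F_2$, and each of them satisfies (i). By the diagonal process it suffices to fix $s,s'$ and to find, in any free sequence, a subsequence on which the solutions of
$$
h_a^{-1}sh_b=h_c^{-1}s'h_d,\qquad a\ne c,\quad b\ne d,
$$
give only finitely many elements of $\Gamma$. By Ramsey's theorem we may assume that the validity of this equation depends only on the order type of $(a,b,c,d)$, including equalities. We claim that the terms with even indices will do.

Consider a solution with even indices. If some index occurred only once, we could increase it by one and get another solution, which is impossible since the other three elements determine the fourth. So either $a=b$, $c=d$, or $a=d$, $b=c$. In the first case $h_a^{-1}sh_a=h_c^{-1}s'h_c$ holds for all $a<c$ or for all $a>c$, and each alternative gives a single element. In the second case $sh_bh_a^{-1}=h_ah_b^{-1}s'$ holds for all $a\in\{a_1,a_2\}$ and $b\in\{b_1,b_2\}$, with four suitable distinct indices. Then
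$$
sh_{b_1}h_{b_2}^{-1}s^{-1}=h_ah_{b_1}^{-1}h_{b_2}h_a^{-1}\qquad(a=a_1,a_2),
$$
which contradicts freeness.
\end{proof}

Write $H=H_M$. Take two copies of $\Gamma$, whose points will be called {\it sites\/} and {\it nodes}, and join the site $x$ to the nodes $xh$, $h\in H$. Since $H$ is free, this is an $M$-regular forest $\cT$. Orient each of its trees towards a root, so that every vertex has at most one outgoing edge. The orientation is used only in estimates.

Let $A(x,y)=M^{-1/2}$ for $y\in xH$ and $A(x,y)=0$ otherwise, and put $K_M=AA^*-1$. Thus $K_M(x,x')=1/M$ if the sites $x\ne x'$ have a common node, and $K_M(x,x')=0$ otherwise. Splitting the edges according to their direction writes $A$ as a sum of two contractions, so $\|K_M\|\le3$. Also $\|K_M\|_2^2=1-1/M$. Both $K_M(e,\cdot)$ and $K_M^2(e,\cdot)$ are supported in the group generated by $H_M$, which eventually misses any given element other than $e$. Hence $K_M\to0$ and $K_M^2\to1$ entrywise, and \eqref{eK} follows.

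\subsection{Main construction}

Let $\nu$ be a tame measure, and let $V,f^1,\dots,f^r$ be functions of one letter. Assume that $(V_x)$ is white, that $\Ex_\nu f^i=0$ and that $|f^i|\le1$. Constants in this section may depend on these data but not on $M$, which is large.

Take $a_d(v)$ from Lemma~\ref{lPos} for the finitely many values $v$ of $V$. We have $\Ex a_d(V)=0$ for $d=1,2,3$. Together with \eqref{eLS} and whiteness, this gives a finite set $F\subset\Gamma$ such that for $d_x\ge1$
\begin{equation}\label{eVanish}
\kappa_B\bigl(a_{d_x}(V_x)\bigr)=0\quad\text{if }\sum d_x\le3,\ \text{ or if }\sum d_x\le5\text{ and }B^{-1}B\not\subset F.
\end{equation}
Take $F'$ from Lemma~\ref{lFree}, and enlarge it to be symmetric and to contain $e$.

At each node $y$ place independent uniform variables $\omega_y\in\{0,1\}$ and $b_y\in\{\pm1\}$. Call $y$ {\it active\/} if $\omega_y=1$ and $\omega$ vanishes on $yF'\setminus\{y\}$. This has probability $\beta=2^{-|F'|}$, and distinct active nodes satisfy $y^{-1}y'\notin F'$. Call a site $x$ {\it good\/} if $xH$ contains at most $2\beta M$ active nodes. By Chebyshev's inequality this has probability $1-O(1/M)$. Put
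$$
\Phi_x=1+\mathbf 1_{\{x\text{ good}\}}\sum_{d\ge1}a_d(V_x)\,(\beta M)^{-d/2}\,e_d(b_y:\ y\in xH\text{ active}).
$$
By Lemma~\ref{lPos}, $\Phi_x>0$. For finite $\Lambda\subset\Gamma$ define a probability measure
\begin{equation}\label{eRiesz}
\nu_{M,\Lambda}=\frac1{Z_\Lambda}\Bigl(\Ex_{\omega,b}\prod_{x\in\Lambda}\Phi_x\Bigr)\,\nu,
\end{equation}
where $Z_\Lambda$ is the normalizing constant.

Let $\mathcal F$ consist of the functions $f^i$ and the indicators of letters.

\begin{defn}
A {\it diagram\/} consists of the following data:
\begin{itemize}
\item a finite set of edges of $\cT$ in which every node has even degree;
\item a finite set of marks $(x,\varphi_x)$ at distinct sites, with $\varphi_x\in\mathcal F$;
\item a partition into {\it blocks\/} of its sites, that is, of the sites which are marked or incident to one of its edges.
\end{itemize}
Its nodes are those incident to its edges. We require that the multigraph $G$ obtained by contracting each block to a point be nonempty and connected. We write $E$, $j$ and $n$ for the numbers of edges, marks and blocks. Note that $E$ is even.
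\end{defn}

The {\it value\/} of a block $B$ is $\kappa_B(\varphi_x\,a_{d_x}(V_x))$, where $d_x$ is the degree of $x$ and $\varphi_x=1$ at unmarked sites. For a finite set $\cS$ of diagrams put $W(\cS)=0$ if two of them share a site or a node. Otherwise let $W(\cS)$ be the product of the values of all blocks, of a factor $(\beta M)^{-1/2}$ for each edge, and of the probability that all nodes are active and all sites incident to edges are good.

Expand $\Ex_\nu\Ex_{\omega,b}\prod_{x\in\Lambda}\Phi_x\prod_{x\in B}\varphi_x$. Averaging over $b$ leaves the sets of edges with even degrees at the nodes. Then apply \eqref{eCum} and split each term into connected components. The result is the sum of $W(\cS)$ over the sets $\cS$ with the given marks whose edges have their sites in $\Lambda$.

Call a block {\it small\/} if it is unmarked and has degree at most $5$ in $G$, and {\it large\/} otherwise. We have $W(\cS)=0$ unless every diagram in $\cS$ satisfies:
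\begin{itemize}
\item[(D1)] every unmarked block has degree at least $4$;
\item[(D2)] the edges of a small block end at distinct nodes;
\item[(D3)] two distinct small blocks have at most one common adjacent node;
\item[(D4)] the diagram is not a single mark $(x,f^i)$ without edges.
\end{itemize}
Indeed, (D1) follows from \eqref{eVanish}, and (D4) from $\Ex_\nu f^i=0$. A small block $B$ of nonzero value has $B^{-1}B\subset F$, so Lemma~\ref{lFree}(i) gives (D2). For (D3), let $x_1,x_2$ lie in one small block and $x_1',x_2'$ in another, and suppose that $y_1=x_1h=x_1'h'$ and $y_2=x_2l=x_2'l'$ are distinct nodes. Then $h\ne h'$, $l\ne l'$ and
$$
y_1^{-1}y_2=h^{-1}(x_1^{-1}x_2)l=h'^{-1}(x_1'^{-1}x_2')l'.
$$
By Lemma~\ref{lFree}(ii) this element lies in $F'$, so $y_1$ and $y_2$ cannot both be active.

From now on diagrams are assumed to satisfy (D1)--(D4). They will be our pieces. The support of a diagram consists of its sites and of the sets of nodes $xHF'$, for all sites $x$ incident to its edges. Then $W$ is multiplicative over disjoint supports, it is invariant under $\Gamma$, and for a constant $C_0$ we can take
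$$
w(\gamma)=C_0^EM^{-E/2}\prod_{\text{blocks }B}\|\kappa_B\|.
$$

\subsection{Counting diagrams}

Let $x$ be a site of a diagram. Traverse a spanning tree of $G$ away from the block of $x$, and count the edges passed against the orientation of $\cT$. Let $\alpha_x$ be the minimum of this {\it cost\/} over all spanning trees, and put
$$
\gain_x=E/2-\alpha_x\in\Z .
$$

\begin{lem}\label{lCount}
The diagrams containing a given site $x$, with given $E$ and $j$ and with $\gain_x=g$, have total weight at most $C^{E+j}M^{-g}$.
\end{lem}

\begin{proof}
A diagram has $N\le j+2E$ sites and nodes. Take a spanning tree of $G$ of least cost. In each block attach the remaining sites to the site through which the block is entered; in the first block this is $x$. We obtain a plane tree with $N$ vertices and three kinds of edges: inside a block, along the orientation, and against it. There are at most $12^N$ such trees.

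Lay a given tree in $\Gamma$, starting from $x$. An edge along the orientation can be laid in at most one way, and an edge against it in at most $M$ ways. The blocks of size $i$ through a known site contribute $\sum\|\kappa_B\|\le C^i$; their other sites are matched with vertices of the plane tree according to a fixed enumeration of $\Gamma$. Now all vertices and blocks are known. Since $\cT$ is a forest, the vertices span fewer than $N$ edges, so there are at most $2^N$ choices for the edge set. There are at most $(1+|\mathcal F|)^N$ choices for the marks. The total is at most $C^{E+j}M^{\alpha_x-E/2}$.
\end{proof}

A diagram is called {\it principal\/} if it has two edges and two blocks, each block containing exactly one mark.

\begin{lem}\label{lGain}
Let $x$ be a site of a diagram.
\begin{itemize}
\item[(a)] We have $\gain_x\ge2-2j+E/1000$.
\item[(b)] If $j=1$ and $E>0$, then $\gain_x\ge2$ unless $n=1$ and $E=2$.
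\item[(c)] If $j=2$, $E>0$ and the marked sites are $x,x'$, then $\gain_x+\gain_{x'}\ge1$ unless the diagram is principal.
\end{itemize}
\end{lem}

\begin{proof}
If $E=0$, then $j\ge1$ and $\gain_x=0$. So let $E>0$; then all blocks have positive degree.

At each node order the edges cyclically. Join two distinct blocks if they own consecutive edges at some node. This defines a connected simple graph $\hat G$ on the blocks, in which a block has degree at most twice its degree in $G$. Call an ordered pair $(B,B')$ of neighbours in $\hat G$ {\it easy\/} if some edge points from $B$ to a node adjacent to $B'$. A node has at most one outgoing edge, so every edge of $\hat G$ is easy in at least one direction.

In a spanning tree of $\hat G$ rooted at the block of $x$, call a non-root block $B$ {\it cheap\/} if the pair (parent of $B$, $B$) is easy. Choose the tree with the largest number $q$ of cheap blocks. In $G$, each block can be reached from its parent through a node at cost at most $2$, and at cost at most $1$ if it is cheap. Each remaining node has an incoming edge and can be reached at no cost. Hence $\alpha_x\le2(n-1)-q$, that is,
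\begin{equation}\label{eGain}
\gain_x\ge2+q+\tfrac12(E-4n).
\end{equation}

We claim that {\it every edge of $\hat G$ outside the tree has an endpoint which is cheap or has a cheap parent}. Write this edge as an easy pair $(B,B')$. If $B$ is not a descendant of $B'$, we could make $B$ the parent of $B'$; so by maximality $B'$ is already cheap. Suppose that $B$ is a descendant of $B'$ and is not cheap. Its parent $B''$ differs from $B'$, and $(B,B'')$ is easy. We could make $B'$ the parent of $B$ and $B$ the parent of $B''$; so by maximality $B''$ is already cheap. This proves the claim.

(a) Let $\Delta$ be the total degree in $G$ of the large blocks. Call a block {\it plain\/} if it is small and all its neighbours in $\hat G$ are small. There are at most $\Delta$ large blocks, and they have at most $2\Delta$ neighbours. Small blocks have degree at most $10$ in $\hat G$. Thus at most $3\Delta$ blocks are not plain, and they meet at most $22\Delta$ edges of $\hat G$.

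By (D1)--(D3) a plain block has at least four neighbours in $\hat G$: take the cyclic successors of its edges. So $\hat G$ has at least $2(n-3\Delta)$ edges, and at least $n-6\Delta$ of them lie outside the tree. At most $11q$ plain blocks are cheap or have a cheap parent. By the claim, $n-6\Delta\le22\Delta+110q$, whence
$$
E\le5n+\Delta\le141\Delta+550q.
$$
Now $E-4n=\sum_B(\deg B-4)$. A small block contributes at least $0$, a large unmarked block at least $\frac13\deg B$, and a marked block at least $\frac13\deg B-4$. Therefore \eqref{eGain} gives $\gain_x\ge2-2j+q+\Delta/6$, and $q+\Delta/6\ge E/1000$.

(b) Here $E-4n$ is even and at least $-3$. If $\gain_x\le1$, then \eqref{eGain} forces $q=0$ and $E-4n=-2$. So the marked block has degree at most $2$, all other blocks are small, and by the claim $\hat G$ is a tree. If $n\ge2$, this tree has an unmarked leaf. Its edges end at four or more distinct nodes, all adjacent to its only neighbour. That neighbour has degree at least $4$, so it is small, contrary to (D3). Hence $n=1$ and $E=2$.

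(c) If the marks lie in one block, then $E-4n\ge-3$ and \eqref{eGain} suffices. Suppose that they lie in distinct blocks, of degrees $d$ and $d'$. A shortest path between these blocks in $G$ has $\ell$ nodes, $\ell+1$ blocks and $2\ell$ edges. Begin both spanning trees with this path. Each of its edges is passed against the orientation in exactly one of them. Further blocks cost at most $2$ each, so
$$
\alpha_x+\alpha_{x'}\le2\ell+4(n-\ell-1),\qquad E\ge d+d'+4(n-2).
$$
Thus $\gain_x+\gain_{x'}\ge d+d'+2\ell-4$, which is positive unless $d=d'=\ell=1$. In that case, if $n=2$ the diagram is principal. If $n>2$, connectedness gives a third block adjacent to the node of the path. It costs at most $1$, so the inequality is strict.
\end{proof}

We write $\gamma\ni x$ if $x$ is a site of $\gamma$. Since $|s(\gamma)|\le j+E+|F'|ME$, there is a constant $C_1$ such that
$$
w(\gamma)\exp(2|s(\gamma)|/M)\le\tilde w(\gamma):=C_1^{E+j}w(\gamma).
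$$

\begin{lem}\label{lSums}
Uniformly in $x$,
\begin{gather}
\sum_{\gamma\ni x,\ j=0}\tilde w(\gamma)=O(M^{-2-1/1000}),\qquad
\sum_{\gamma\ni x,\ j\ge1}M^{-3j}\tilde w(\gamma)=O(M^{-3}),\label{eS1}\\
\sum_{\gamma\ni x,\ j=1,\ E>0}\tilde w(\gamma)=o(M^{-1}).\label{eS2}
\end{gather}
Let $R(x,x')$ be the sum of $\tilde w$ over the diagrams whose marked sites are exactly $x\ne x'$. Let $R'$ be its part coming from non-principal diagrams with $E>0$. Then $\|R\|=O(1)$ and $\|R'\|=o(1)$.
\end{lem}

\begin{proof}
For given $E$ the cost takes at most $E+1$ values. So \eqref{eS1} follows from Lemmas~\ref{lCount} and~\ref{lGain}(a) by summing geometric series.

In \eqref{eS2} the diagrams with $\gain_x\ge\max(2,E/1000)$ contribute $O(M^{-2})$. Each remaining diagram has $E=2$ and a single block $B\ni x$ of at most three sites, two of which have a common node. A given block supports boundedly many such diagrams, each with $\tilde w\le CM^{-1}\|\kappa_B\|$. By Lemma~\ref{lFree}(i), any fixed block ceases to be of this kind for large $M$. Tameness and invariance now give \eqref{eS2}.

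Consider the part of $R'$ with given $E$, $\gain_x=g$ and $\gain_{x'}=g'$. By Lemma~\ref{lCount} its row sums are at most $C^EM^{-g}$ and its column sums are at most $C^EM^{-g'}$. By the Schur test and Lemma~\ref{lGain} its norm is at most
$$
C^EM^{-(g+g')/2}\le C^EM^{-\max(1/2,\ E/1000-2)}.
$$
Summing over $g,g',E$ gives $\|R'\|=o(1)$. Finally, the matrix $U(x,x')=\|\kappa_{\{x,x'\}}\|$ lies in $\cN_1$, and $R-R'\le C(U+UK_MU)$ entrywise.
\end{proof}

\subsection{Convergence of the product}

\begin{lem}\label{lLimit}
For large $M$ the measures \eqref{eRiesz} converge weakly, as $\Lambda\uparrow\Gamma$, to an invariant tame measure $\nu_M$. As $M\to\infty$, its one-letter marginal converges to that of $\nu$. With $f=(f^i)$ and $u=\Cov_\nu(f,V)$,
$$
\bigl\|\Cov_{\nu_M}f-\Cov_\nu f-\tfrac14uK_Mu^*\bigr\|\to0 .
$$
\end{lem}

\begin{proof}
Put $z_\gamma=M^{1/2000}$ if $j=0$, put $z_\gamma=M^{-1}$ if $j=1$ and $E>0$, and put $z_\gamma=M^{-3j}$ otherwise. By Lemma~\ref{lSums}, $\sum_{\gamma\ni x}z_\gamma\tilde w(\gamma)=o(M^{-2})$. A given site or node lies in $s(\gamma)$ only if $\gamma$ contains one of at most $|F'|M$ specified sites. Hence \eqref{eKP} holds with $a=1/M$, and
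\begin{equation}\label{ePin}
\sum_{\mm:\ \mm_\gamma\ge1}|c(\mm)|z^\mm\le z_\gamma\tilde w(\gamma).
\end{equation}

If $\mm$ carries $J$ marks, then $z^\mm\ge M^{-3J}$. So the sum of $|c(\mm)|$ over all $\mm$ with $J$ marks, one of them at $e$, is at most $M^{3J}$. By Remark~\ref{rMarks}, a cumulant of $\nu_{M,\Lambda}$ is the sum of $c(\mm)$ over the $\mm$ with prescribed marks whose edges have their sites in $\Lambda$. The coefficients do not depend on $\Lambda$, so the cumulants converge to the unrestricted sums. These sums are invariant under $\Gamma$. Hence $\nu_M$ exists and is invariant. Taking indicators of letters as marks, we see that it is tame.

Consider the sum with a single mark $(x,\varphi)$. The diagram without edges, taken alone, gives $\Ex_\nu\varphi$. If unmarked diagrams are added to it, $z^\mm$ grows by a factor of at least $M^{1/2000}$, so by \eqref{ePin} these terms give $o(1)$. The terms whose marked diagram has edges give $o(1)$ by \eqref{ePin} and \eqref{eS2}. Thus one-letter marginals converge, and so do the covariances at coinciding sites.

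For $x\ne x'$, the covariance of $f^i_x$ and $f^{i'}_{x'}$ is the sum of $c(\mm)$ over the $\mm$ with these two marks. We divide the terms into three classes.

First, the marks may lie in different diagrams. Both have edges by (D4), so $z^\mm\ge M^{-2}$. By \eqref{ePin} and \eqref{eS2}, the absolute row and column sums of the resulting matrix are at most $M^2\cdot M^{-1}\cdot o(M^{-1})=o(1)$.

Second, $\mm$ may consist of a diagram with both marks and at least one unmarked diagram. By \eqref{ePin} these terms are bounded entrywise by $M^{-1/2000}R$, whose norm tends to zero.

Third, $\mm$ may be a single diagram $\gamma$, and then $c(\mm)=W(\{\gamma\})$. The diagram without edges gives the covariance under $\nu$. Non-principal diagrams with edges are dominated by $R'$. A principal diagram has disjoint blocks $\{x,x_1\}$ and $\{x',x_2\}$, where possibly $x_1=x$ or $x_2=x'$, and $x_1,x_2$ have a common node. This node is active and $x_1,x_2$ are good with probability $\beta+O(1/M)$. Since $a_1(v)=v/2$, we get
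$$
W(\{\gamma\})=\tfrac14\,\Cov_\nu(f^i_x,V_{x_1})\,K_M(x_1,x_2)\,\Cov_\nu(V_{x_2},f^{i'}_{x'})\,\bigl(1+O(1/M)\bigr).
$$
The entries of $u$ lie in $\cN_1$, and $K_M$ has nonnegative entries and bounded norm. So the relative error contributes $O(1/M)$ in norm. The terms of $\frac14uK_Mu^*$ which do not correspond to principal diagrams have $x=x'$, $x=x_2$ or $x'=x_1$. As $K_M\le1/M$ entrywise, their absolute row and column sums are $O(1/M)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tPert}]
We may centre and rescale the components of $f$. Given $\eps>0$, take $Q$ and $V$ from Lemma~\ref{lWhite}, so that $\Cov(f,V)=\frac12uQ^*$. The process $(\xi_x,f_x,V_x)$ is tame by Lemma~\ref{lLocal}, and we apply Lemma~\ref{lLimit} to it. The measures \eqref{eRiesz} are absolutely continuous with respect to its law. Hence the local relations expressing $f_x$ through $\xi$ persist in the limit. Project $\nu_M$ to the first component; the projection is tame by Lemma~\ref{lLocal}. This proves the assertion with $uQ^*K_MQu^*$ in place of $uK_Mu^*$. It remains to let $\eps$ tend to zero sufficiently slowly as $M\to\infty$.
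\end{proof}

\section{Convergence of spectral densities}

\subsection{Preliminary lemmas}

An {\it observable\/} is a formal finite sum $Y=\sum T_if^i$, with $T_i\in\cN$ and $f^i$ local. For every tame $\nu$ it defines elements
$$
Y_x=\sum_{i,y}T_i(x,y)\,(f^i_y-\Ex_\nu f^i)\in L^2_0(\nu).
$$
The series converges because $\Cov_\nu f^i$ is bounded. The operator $\Theta_Y:\delta_x\mapsto Y_x$ from $\ell^2(\Gamma)$ to $L^2_0(\nu)$ is bounded and equivariant. We have $\Cov_\nu(Y,Y')=\Theta_Y^*\Theta_{Y'}$ and $\Cov_\nu(TY,T'Y')=T\Cov_\nu(Y,Y')T'^*$. For an observable, or a column of observables, put $\|Y\|_\nu^2=\tau(\Cov_\nu Y)=\Ex_\nu|Y_e|^2$.

\begin{lem}\label{lObs}
Let $\nu$ be tame, $Y$ a finite column of observables, and $V$ an observable with $\|\Cov_\nu V\|\le1$. There are local functions $V_M$ and tame measures $\nu_M$ such that $\|\Cov_\nu V_M\|\le1$, $\|V_M-V\|_\nu\to0$ and, with $u_M=\Cov_\nu(Y,V_M)$,
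$$
\bigl\|\Cov_{\nu_M}Y-\Cov_\nu Y-\tfrac1{16}u_MK_Mu_M^*\bigr\|\to0 .
$$
The sequence $u_M$ is bounded in norm and converges to $\Cov_\nu(Y,V)$ in $\|\cdot\|_2$. Moreover $\|Y^i\|_{\nu_M}\to\|Y^i\|_\nu$ for every component of $Y$, and the means of finitely many given local functions can be made to converge to their means under $\nu$.
\end{lem}

\begin{proof}
Truncating the operators in $V$, choose a local $V'$ with $\|V'-V\|_\nu<\eps$. Put $T=\Cov_\nu V'$ and take the polar decomposition $\Theta_{V'}=UT^{1/2}$. Then $T^{1/2}$ is within $\eps$ of the contraction $U^*\Theta_V$ in $\|\cdot\|_2$. The contraction nearest to $T^{1/2}$ in this norm is $\min(T^{1/2},1)$. So $V''=\min(1,T^{-1/2})V'$ satisfies $\|\Cov_\nu V''\|\le1$ and $\|V''-V'\|_\nu<\eps$. The operator $\min(1,T^{-1/2})$ is a norm limit of finite range operators. Thus $V$ is a limit of local functions with covariance at most $1$.

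Apply Theorem~\ref{tPert} to these functions, including in $f$ the given local functions and those occurring in $Y$, and let the approximation improve slowly with $M$. The assertions on $u_M$ follow from $u_M=\Theta_Y^*\Theta_{V_M}$. They imply, by \eqref{eK}, that each diagonal entry of $u_MK_Mu_M^*$ has trace tending to zero.
\end{proof}

Now fix a representation $\pi$ commensurable with $\lambda$, and the corresponding $k$. Identify $\pi$ with the restriction of $\lambda^{\oplus k}$ to the range of a projection $p$, which is a $k\times k$ matrix over $\cN$. The components of an isometric embedding $\lambda\subset\pi^{\oplus k}$ are columns $v_1,\dots,v_k$ over $\cN$ with
\begin{equation}\label{eFrame}
pv_i=v_i,\qquad\sum_iv_i^*v_i=1 .
\end{equation}
Let $\cN_p$ be the algebra of matrices $S=pSp$, with unit $p$. Inverses and logarithms of its elements are taken within $\cN_p$.

We use the alphabet $\{\pm1\}^k$. Let $\xi$ be the column of coordinate functions and put
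$$
X=p\xi,\qquad S(\nu)=\Cov_\nu X\in\cN_p .
$$
Call a tame measure {\it nondegenerate\/} if $S(\nu)$ is invertible in $\cN_p$. The uniform Bernoulli measure is nondegenerate, with $S=p$. For a local function $g$, let $d_\nu(g)$ be the squared distance in $L^2(\nu)$ from $g-\Ex_\nu g$ to the closed span of the components of the $X_x$, $x\in\Gamma$.

\begin{lem}\label{lStep}
Let $\nu$ be nondegenerate, $S=S(\nu)$, $g$ a local function, $0<t\le1/2$ and $\eps>0$. There is a nondegenerate tame measure $\nu'$ such that, with $S'=S(\nu')$ and $c=2^{-12}/k$,
\begin{itemize}
\item[(a)] $\|S'-S\|_2\le t^2\|S\|_2+\eps$;
\item[(b)] $\tau(\log S')\ge\tau(\log S)-t^4-\eps$;
\item[(c)] $d_{\nu'}(g)\le(1-ct^2)\,d_\nu(g)+\eps$.
\end{itemize}
In addition, the means of finitely many given local functions and the norms of finitely many given observables can be kept arbitrarily close to their values under $\nu$.
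\end{lem}

\begin{proof}
Define observables $Y=S^{-1/2}X$ and $r=g-\Cov_\nu(g,Y)Y$, and put $R=\Cov_\nu r$. Then $\Cov_\nu Y=p$, $\Cov_\nu(r,Y)=0$ and $d_\nu(g)=\tau(R)$. Choose $\delta>0$ so that $\rho=R(R+\delta)^{-1/2}$ satisfies $\tau(\rho^2)\ge\tau(R)/2$. By \eqref{eK} and \eqref{eFrame},
$$
\sum_i\|\rho K_Mv_i^*\|_2^2=\tau(\rho^2K_M^2)\to\tau(\rho^2).
$$
So for one of the columns $v=v_i$, along a subsequence of $M$ to which we restrict ourselves,
\begin{equation}\label{eSignal}
\|\rho K_Mv^*\|_2^2\ge\tau(R)/(2k)-o(1).
\end{equation}
Put $V=t\,v^*Y+\frac12(R+\delta)^{-1/2}r$. Then $\Cov_\nu V\le t^2+\frac14\le1$, and
$$
\Cov_\nu(Y,V)=tv,\qquad\Cov_\nu(r,V)=\rho/2 .
$$
Apply Lemma~\ref{lObs} to $V$ and to the column formed by $Y$, $r$ and the given observables. We show that $\nu'=\nu_M$ will do for large $M$.

Write $\Cov_{\nu_M}Y=p+J_M$, where $J_M\in\cN_p$. Since $\Cov_\nu(Y,V_M)$ is a contraction,
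$$
\|J_M\|\le\tfrac3{16}+o(1),\qquad\bigl\|J_M-\tfrac{t^2}{16}vK_Mv^*\bigr\|_2\to0 .
$$
Thus $S'=S^{1/2}(p+J_M)S^{1/2}$ is invertible. H\"older's inequality gives $\|S^{1/2}vK_Mv^*S^{1/2}\|_2\le3\|S\|_2$, which proves (a). By \eqref{eK}, $\tau(J_M)\to0$ and $\|J_M\|_2\le t^2+o(1)$. The Fuglede--Kadison determinant $\exp\tau(\log|\cdot|)$ is multiplicative on invertible elements \cite{FK}, and $\log(1+s)\ge s-s^2$ for $|s|\le1/2$. Hence
$$
\tau(\log S')-\tau(\log S)=\tau(\log(p+J_M))\ge\tau(J_M)-\|J_M\|_2^2,
$$
which proves (b).

Finally put $L=\frac t{32}\rho K_Mv^*$. Then $\|\Cov_{\nu_M}(r,Y)-L\|_2\to0$, $\|r\|_{\nu_M}^2\to\tau(R)$ and $\|\Cov_{\nu_M}Y\|\le2$. The observable $r-\frac12LY$ has the form $g-BX$ with a row $B$ over $\cN$. Therefore
$$
d_{\nu_M}(g)\le\bigl\|r-\tfrac12LY\bigr\|_{\nu_M}^2\le\tau(R)-\|L\|_2^2+\tfrac12\|L\|_2^2+o(1),
$$
and (c) follows from \eqref{eSignal}.
\end{proof}

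\subsection{Spectral type of the limit action}

\begin{proof}[Proof of Theorem~\ref{tMain}]
Put $t_n=\frac12n^{-1/2}$, so that $\sum t_n^4<\infty$. Choose a sequence $g_n$ of indicators of cylinders such that, for the indicator $g$ of every cylinder, $\sum_{n:\,g_n=g}t_n^2=\infty$.

We construct nondegenerate tame measures $\nu_n$, starting from the uniform Bernoulli measure $\nu_1$, and write $S_n=S(\nu_n)$. Given $\nu_n$, choose finite range rows $B_{i,n}$, $i\le n$, and a finite range matrix $p_n$ over $\cN$, so that the following strict inequalities hold for $\mu=\nu_n$ and all $i\le n$:
\begin{gather}
|\Ex_\mu g_i-\Ex_{\nu_n}g_i|<2^{-n},\qquad\|X-p_n\xi\|_\mu<2^{-n},\label{eKeep1}\\
\|g_i-B_{i,n}X\|_\mu^2<d_{\nu_n}(g_i)+2^{-n}.\label{eKeep2}
\end{gather}
Obtain $\nu_{n+1}$ from Lemma~\ref{lStep} with $g=g_n$, $t=t_n$ and $\eps=2^{-n}$. By the last assertion of that lemma, we can require $\mu=\nu_{n+1}$ to satisfy the finitely many inequalities \eqref{eKeep1}, \eqref{eKeep2} of the stages $1,\dots,n$. Since $\tau(S_iS(\mu))=\|S_i^{1/2}X\|_\mu^2$, we can also require
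\begin{equation}\label{eOrth}
|\tau(S_i(S_{n+1}-S_n))|<2^{-n},\qquad i\le n .
\end{equation}

{\it The limit process is linear.} By \eqref{eKeep1} the measures $\nu_n$ converge weakly to an invariant probability measure $\nu$, and the centred local functions $p_n\xi$ form a Cauchy sequence in $L^2_0(\nu)^k$. Let $X^\infty$ be its limit. The same inequalities show that joint second moments of finitely many $X_x$ and centred local functions under $\nu_n$ converge to those of the $X^\infty_x$ and the same centred functions under $\nu$.

Let $g$ be the indicator of a cylinder. For all large $n$, by \eqref{eKeep2} and Lemma~\ref{lStep}(c),
$$
d_{\nu_{n+1}}(g)\le\bigl(1-ct_n^2\,\mathbf 1_{\{g_n=g\}}\bigr)\,d_{\nu_n}(g)+2^{-n}.
$$
Hence $d_{\nu_n}(g)\to0$. Passing to the limit in \eqref{eKeep2} for fixed $n$, and then letting $n\to\infty$, we see that $g-\Ex_\nu g$ lies in the closed span of the components of the $X^\infty_x$. So these components span $L^2_0(\nu)$.

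{\it The spectral densities converge.} By Lemma~\ref{lStep}(a) and \eqref{eOrth},
$$
\bigl|\,\|S_{n+1}\|_2^2-\|S_n\|_2^2\,\bigr|\le2t_n^4\|S_n\|_2^2+4\cdot2^{-n}.
$$
Thus $\|S_n\|_2$ is bounded and converges. For $m>n$,
$$
\|S_m-S_n\|_2^2=\|S_m\|_2^2-\|S_n\|_2^2-2\tau(S_n(S_m-S_n)),
$$
and by \eqref{eOrth} this tends to zero as $n\to\infty$. So $S_n$ converges in $\|\cdot\|_2$ to a positive square integrable operator $S_\infty$ affiliated with $\cN_p$. Its matrix is the Gram matrix of the components of the $X_x^\infty$.

{\it The limit density is nondegenerate.} By Lemma~\ref{lStep}(b) there is a constant $C$ such that $\tau(\log(S_n+\delta p))\ge\tau(\log S_n)\ge-C$ for all $n$ and $\delta>0$. Lipschitz functions of self-adjoint operators are continuous in $\|\cdot\|_2$, so the outer inequality passes to $S_\infty$. Let $q\le p$ be the projection onto the kernel of $S_\infty$ in the range of $p$. For $0<\delta<1$ we obtain
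$$
-C\le\tau(\log(S_\infty+\delta p))\le\tau(q)\log\delta+\tau(S_\infty).
$$
Letting $\delta\to0$ gives $q=0$.

Let $\delta_{i,x}$ be the standard basis of $\ell^2(\Gamma)^k$. The vectors $S_\infty^{1/2}\delta_{i,x}$ have the same Gram matrix as the components of the $X_x^\infty$, and $\Gamma$ permutes both families in the same way. The projection onto their orthogonal complement in the range of $p$ belongs to $\cN_p$ and annihilates $S_\infty^{1/2}$, so it is zero. Therefore the Koopman representation of $\nu$ is isomorphic to $\pi$.

The action is mixing because $\pi\subset\lambda^{\oplus k}$, and faithful because $\lambda\subset\pi^{\oplus k}$. By a theorem of Tucker-Drob \cite{TD}, in a mixing action of a countably infinite group almost every stabilizer equals one and the same finite normal subgroup. Hence the action is essentially free.
\end{proof}

\begin{proof}[Proof of the corollaries]
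Corollary~\ref{cSimple} is the case $\pi=\lambda^{\oplus n}$. For Corollary~\ref{cICC} it suffices to realize each dimension $d\in(0,\infty]$. A Bernoulli shift gives $d=\infty$. For finite $d$ take an integer $n\ge d$, and let $U\in\cN$ be the right translation by an element of infinite order. The operator $U+U^*$ has a continuous distribution with respect to $\tau$, so it has a spectral projection of trace $d/n$. The sum $\pi$ of $n$ copies of its range has dimension $d$. Since $\Gamma$ is ICC, $\lambda_{\mathbb C}$ embeds in a finite multiple of $\pi_{\mathbb C}$. Restricting scalars, we see that $\lambda$ embeds in a finite multiple of $\pi$, and Theorem~\ref{tMain} applies.
\end{proof}

\end{document}
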